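\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand\bR{\mathbb{R}}
\newcommand\osc{\operatornamewithlimits{osc}}
\newcommand\Div{\operatorname{div}}

\begin{document}

\title[Divergence form equations with drift in $L_{d+1}$]
{On parabolic equations in divergence form with drift in $L_{d+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider uniformly parabolic equations in divergence form with measurable coefficients. The drift is of class $L_{q}$ in time and $L_{p}$ in space, has arbitrary size, and nothing is assumed about its divergence. For $q<\infty$ we prove that the a priori Harnack inequality holds if and only if $d/p+1/q\leq1$ and $q\geq2$. In particular, the classical exponent $d+2$ can be lowered to $d+1$ and no further. We also prove that $d+1$ is the least exponent for which a critical Morrey bound of arbitrary size on the drift implies a H\"older estimate, even for the heat equation.
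\end{abstract}

\maketitle

\section{Introduction and main results}

Fix an integer $d\geq2$ and a number $\delta\in(0,1]$. We write $z=(t,x)$ for points of $\bR\times\bR^{d}$ and $B_{R}$ for the open ball in $\bR^{d}$ of radius $R$ centered at the origin. Put
$$
C_{R}=[0,R^{2})\times B_{R},\quad C_{R}(z)=z+C_{R},\quad
\partial'C_{R}=\bar C_{R}\setminus C_{R}.
$$
The norm in $L_{p,q}$ is the $L_{q}$-norm in $t$ of the $L_{p}$-norm in $x$.

Let $a(t,x)$ be a Borel $d\times d$ matrix-valued function such that
\begin{equation}\label{ell}
a^{ij}\xi^{i}\xi^{j}\geq\delta|\xi|^{2},\quad
|a\xi|\leq\delta^{-1}|\xi|,\quad \xi\in\bR^{d},
\end{equation}
and let $b(t,x)$ be a Borel vector field. We study the operator
$$
Lu=\partial_{t}u+D_{i}(a^{ij}D_{j}u)+b^{i}D_{i}u .
$$
A {\em solution\/} of $Lu=f$ in $C_{R}$ is a function $u\in L_{2,\infty}(C_{R})$ with $Du\in L_{2}(C_{R})$ and $b^{i}D_{i}u\in L_{1}(C_{R})$ that satisfies the equation in the sense of distributions. Given $p$ and $q$, we call it {\em admissible\/} if
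$$
I_{|b|>m}\,b^{i}D_{i}u\in L_{p,q}(C_{R})\quad\text{for some }m<\infty .
$$
If $b$ is bounded, all solutions are admissible.

Our principal result is the following.

\begin{theorem}\label{thm harnack}
Let $p,q\in[1,\infty]$, $(p,q)\ne(d,\infty)$, and $K\in(0,\infty)$.

(i) Suppose that
\begin{equation}\label{cond}
\frac{d}{p}+\frac{1}{q}\leq1,\quad q\geq2 .
\end{equation}
If $\|b\|_{L_{p,q}(C_{2})}\leq K$ and $u\geq0$ is an admissible solution of $Lu=0$ in $C_{2}$, then, with $N=N(d,\delta,p,q,K)$,
\begin{equation}\label{harnack}
\sup_{C_{1}(2,0)}u\leq N\inf_{C_{1}}u .
\end{equation}

(ii) If \eqref{cond} is violated, then there is $\delta>0$ for which no such constant $N$ exists, even if only bounded $b$ are allowed. If $d/p+1/q>1$, this happens already for $a=(\delta^{ij})$.
\end{theorem}

The same method yields estimates of the maximum.

\begin{theorem}\label{thm max}
Let $d/p+1/q=1$, $2\leq q<\infty$, and $b,f\in L_{p,q}(C_{R})$.

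(i) Every admissible solution of $Lu=f$ in $C_{R}$ that vanishes on $\partial'C_{R}$ satisfies
\begin{equation}\label{abp}
\sup_{C_{R}}|u|\leq N(d,\delta,p)
\big(R+\|b\|^{q}_{L_{p,q}(C_{R})}\big)^{d/p}\|f\|_{L_{p,q}(C_{R})}.
\end{equation}
A solution that vanishes on $\partial'C_{R}$ and satisfies \eqref{abp} always exists.

(ii) If $R=2$ and $\|b\|_{L_{p,q}(C_{2})}\leq K$, then every admissible solution of $Lu=f$ in $C_{2}$ satisfies
$$
\sup_{C_{1}}|u|\leq N(d,\delta,p,K)
\big(\|u\|_{L_{1}(C_{2})}+\|f\|_{L_{p,q}(C_{2})}\big).
$$
\end{theorem}

\begin{remark}
1. For $b=0$ inequality \eqref{harnack} is due to Moser \cite{Mo_64}. Aronson and Serrin \cite{AS_67} proved it for $d/p+2/q<1$. For the scale invariant case $d/p+2/q=1$ see \cite{LSU} and \cite{NU_12}. Beyond this line the Lebesgue space results known to us require $\Div b$ to vanish or to have a sign; see \cite{NU_12}, \cite{IKR_16}, and the discussion in \cite{AD_23}. Theorem \ref{thm harnack} needs neither such a condition nor smallness. For $p=q$ it replaces $L_{d+2}$ with $L_{d+1}$. For $d=3$ it covers the pair $(6,2)$, hence every $b$ with $b,Db\in L_{2}$. Beyond the scale invariant line the norm of $b$ grows under rescaling to small cylinders, so \eqref{harnack} does not give a modulus of continuity. By \cite{SVZ_13} there is none.

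2. For {\em nondivergence\/} operators, estimate \eqref{abp} with $p=q=d+1$ is the version of the Aleksandrov--Krylov estimate due to Nazarov and Ural'tseva \cite{NU_85}. It is the basis of Krylov's theory of equations with drift in $L_{d+1}$; see \cite{Kr_21} and the book \cite{Kr_26}, where mixed norms are also treated. The proofs of that estimate use the pointwise action of the operator on second derivatives and do not apply to our $L$. The restriction $q\geq2$ does not appear in it.

3. In \cite{Kr_21} the heat equation is studied under the condition
$$
\|b\|^{d+1}_{L_{d+1}(C_{R}(z))}\leq K^{d+1}R ,
$$
with $K$ small for small $R$. In Section \ref{sec morrey} we show that this condition, with {\em any\/} $K$, gives a H\"older estimate for $L$. We also show that the analogous condition with any exponent below $d+1$ does not, even for the heat equation. For Harnack's inequality for nondivergence equations with Morrey drift see \cite{Ch_16} and \cite{Kr_26}.

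4. Our arguments say nothing about the pair $(p,q)=(d,\infty)$.
\end{remark}

\begin{remark}
The estimates above are inherited by limits of solutions with truncated or mollified drifts. However, some restriction on the class of solutions is unavoidable. For $\tau=1-t>0$ set
$$
u=\tau^{-d/6}\Big(6+\frac{|x|^{2}}{\tau}\Big)e^{-|x|^{2}/(4\tau)},\quad
b=-\frac{2(d+3)\,x}{3(2\tau+|x|^{2})},
$$
and set $u=0$, $b=0$ for $t\geq1$. A direct computation shows that $u$ is an unbounded solution of $\partial_{t}u+\Delta u+b^{i}D_{i}u=0$ in $C_{2}$, although $b\in L_{p}(C_{2})$ for all $p<d+2$.
\end{remark}

\begin{remark}
Our main tool is Theorem \ref{thm main}, in which a smoothed minimum of a function plays the role of its convex hull. Several other ideas are borrowed. Sorting points by the size of the gradient (Lemma \ref{lem split}) is suggested by Aleksandrov's treatment of drifts in $L_{d}$; see Section 9.1 of \cite{GT}. The chain of points in Lemma \ref{lem sup} is of the kind used by Landis and in \cite{KS_80}. The use of $\ln u$ on the two sides of a time level comes from \cite{Mo_71}.
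\end{remark}

\section{Auxiliary results}\label{sec aux}

In this section and in the next one we assume that
\begin{equation}\label{line}
d/p+1/q=1,\quad d<p\leq2d ,
\end{equation}
so that $2\leq q<\infty$. Except in the proofs of Theorems \ref{thm harnack} and \ref{thm max}, the coefficients $a$ and $b$ are infinitely differentiable. Put $L_{0}=L-b^{i}D_{i}$. The constants $N$ in this section depend only on $d,\delta,p$.

For $\alpha\geq0$ and $P>1$ with $\alpha/2+1/P<1$ let
$$
\sigma(\alpha,P)=\frac{d/P-\alpha/2}{1-\alpha/2-1/P}.
$$
Since $p>d$, the numbers $\sigma(0,p)=d/(p-1)$ and $\sigma(1,p)=(2d-p)/(p-2)$ satisfy $(d-2)\sigma<d$. Hence we can fix $s\in(1,p/d)$ and $\theta\in(1-2/d,1)$, depending only on $d$ and $p$, such that $s/2+s/p<1$ and
\begin{equation}\label{sigma}
\sigma(0,p),\ \sigma(s,p/s)\in[0,1/\theta].
\end{equation}
The inequality $\sigma(s,p/s)\geq0$ holds because $p\leq2d$. Put $\bar q=p/(p-sd)$.

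With $\beta=2+1/\theta$ define, for $r>0$,
$$
V(r)=\frac{(1-r)_{+}^{\beta}}{r},\quad J=|V'|V^{d-1},\quad
H(r)=\int_{r}^{\infty}V^{d}(\rho)\,d\rho .
$$
We have $|V'|\geq r^{-2}(1-r)_{+}^{\beta}\geq\max(V,V^{2})$. On $(0,1/2]$ we have $|V'|\leq NV^{2}$. On $[1/2,\infty)$ we have $V<1$ and $|V'|\leq NV^{1-1/\beta}$. Since $1/\beta\leq d\theta$, it follows that
\begin{equation}\label{J}
\max(V^{d},V^{d+1})\leq J\leq N\big(V^{d+1}+V^{d(1-\theta)}\big).
\end{equation}

\begin{lemma}\label{lem GN}
Let $\omega>0$ be a Lipschitz function on $\bar B_{R}$ with $\omega\geq1$ on $\partial B_{R}$. Let $v=V(\omega)$ and $\mu\geq|\{\omega<1\}|$, and assume that $\int_{B_{R}}v^{d}\,dx\leq1$. Then for $\sigma\in[0,1/\theta]$
$$
\int_{B_{R}}v^{d+\sigma}\,dx\leq
N\Big(\int_{B_{R}}J(\omega)|D\omega|^{2}\,dx+\mu^{\theta}\Big)^{\sigma}.
$$
\end{lemma}

Proof. The integral over $\{v<4\}$ is at most $N\min(1,\mu)\leq N\mu^{\theta\sigma}$. The function $g=(v^{(d-1)/2}-1)_{+}$ vanishes on $\partial B_{R}$ and satisfies $2g\geq v^{(d-1)/2}$ on $\{v\geq4\}$. Furthermore,
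$$
|Dg|^{2}\leq Nv^{d-3}|V'(\omega)|^{2}|D\omega|^{2}I_{v>1}
\leq NJ(\omega)|D\omega|^{2}.
$$
Since $(d-2)\sigma<d$, the Gagliardo--Nirenberg inequality gives
$$
\int g^{2(d+\sigma)/(d-1)}\,dx\leq N\Big(\int|Dg|^{2}\,dx\Big)^{\sigma}
\Big(\int g^{2d/(d-1)}\,dx\Big)^{1-\sigma(d-2)/d}.
$$
The last factor does not exceed one, and the assertion follows. \qed

The next theorem is our substitute for the Aleksandrov estimate.

\begin{theorem}\label{thm main}
There is $\varepsilon=\varepsilon(d,\delta,p)\in(0,1)$ with the following property. Let $k,R>0$, and let $\psi$ be a smooth function on $\bar C_{R}$ such that
$$
|D\psi|\leq\varepsilon,\quad \partial_{t}\psi\leq\varepsilon k .
$$
Let $U:\bar C_{R}\to(-\infty,\infty]$ be continuous, with $U+\psi\geq0$ on $\partial'C_{R}$. Assume that on $\{U<\infty\}$ the function $U$ is smooth and
$$
L_{0}U\leq\varepsilon k|DU|^{2}+\Lambda(t)+f+h|DU|^{s},
$$
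where $\Lambda,f,h\geq0$ are Borel. Then in $C_{R}$
$$
-(U+\psi)\leq\frac1k+N\int_{0}^{R^{2}}\Big(k^{1+d\theta}\mu^{\theta}(t)+\Lambda(t)
+\|f(t)\|_{L_{p}}^{q}+\|h(t)\|_{L_{p/s}}^{\bar q}\Big)\,dt,
$$
where $\mu(t)=|\{x\in B_{R}:(U+\psi)(t,x)<0\}|$.
\end{theorem}

Proof. Replace $U$ with $kU(t/k^{2},x/k)$, and do the same with $\psi$. Then $\Lambda,f,h$ are dilated and divided by $k$. Because $d/p+1/q=sd/p+1/\bar q=1$, their three integrals are multiplied by $k$. The integral of $\mu^{\theta}$ is multiplied by $k^{2+d\theta}$. Therefore we may assume that $k=1$.

{\em Step 1: a smoothed minimum}. The function $w=\min(U+\psi,0)$ vanishes on $\partial'C_{R}$ and is Lipschitz on $\bar C_{R}$, say with constant $M>0$. For $\lambda\leq-1$ such that $\lambda<\min w(t,\cdot)$ define
$$
F(t,\lambda)=\lambda-\int_{B_{R}}H(w(t,x)-\lambda)\,dx,\quad
\Phi(t)=\sup_{\lambda}F(t,\lambda).
$$
Then
\begin{equation}\label{Phi}
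\Phi(t)\leq\min w(t,\cdot),\quad \Phi(R^{2})=-1 .
\end{equation}
The function $F$ is concave in $\lambda$, and
$$
\partial_{\lambda}F=1-\int_{B_{R}}V^{d}(w-\lambda)\,dx ,
$$
which equals one for large negative $\lambda$.

Suppose that $\gamma:=\min w(t,\cdot)-\lambda\leq1/4$, and let $x_{0}$ be a minimum point. Since $w(t,x_{0})\leq-3/4$, the ball $|x-x_{0}|\leq1/(4M)$ lies in $B_{R}$. On this ball
$$
V(w-\lambda)\geq2^{-\beta}(\gamma+M|x-x_{0}|)^{-1}.
$$
Hence there is $\gamma_{0}>0$, independent of $t$, such that $\partial_{\lambda}F<0$ whenever $\gamma<\gamma_{0}$. It follows that the supremum is attained at some $\lambda(t)\leq\min w(t,\cdot)-\gamma_{0}$ and that
$$
\int_{B_{R}}v^{d}\,dx\leq1,\quad\text{where}\quad v=V(w(t,\cdot)-\lambda(t)).
$$

For $|t'-t|\leq\gamma_{0}/(2M)$ we have $\Phi(t')\geq F(t',\lambda(t))$, with equality at $t'=t$. The function $H$ is continuously differentiable, is Lipschitz on $[\gamma_{0}/2,\infty)$, and vanishes on $[1,\infty)$. Consequently, $\Phi$ is Lipschitz, and at its points of differentiability
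$$
\Phi'(t)=\int v^{d}\,\partial_{t}(U+\psi)\,dx .
$$
Here and below the integrals are over $\{v>0\}$, where $w=U+\psi<0$.

{\em Step 2: the estimate of $\Phi'$}. Fix $t$, write $J$ for $J(w-\lambda(t))$, and put
$$
E=\int J|DU|^{2}\,dx,\quad S=\int J\,dx,\quad Y=E+\mu^{\theta}.
$$
By H\"older's inequality $\int v^{d(1-\theta)}\,dx\leq\mu^{\theta}$. Thus \eqref{J} and Lemma \ref{lem GN} with $\sigma=1$ give $S\leq N(Y+\varepsilon^{2}S)$. For small $\varepsilon$ we obtain
\begin{equation}\label{Y}
S\leq NY,\quad \int v^{d+\sigma}\,dx\leq NY^{\sigma},\quad
\sigma\in[0,1/\theta].
\end{equation}

We have $v=0$ on $\partial B_{R}$ and $D(v^{d})=-d\,J\,(DU+D\psi)$. Integrating by parts and using $v^{d}\leq J$ and $2|DU|\leq1+|DU|^{2}$, we find
\begin{align*}
\Phi'&\leq-d\int Ja^{ij}D_{j}U\,(D_{i}U+D_{i}\psi)\,dx\\
&\qquad+\int v^{d}\big(\varepsilon+\varepsilon|DU|^{2}+\Lambda+f+h|DU|^{s}\big)\,dx\\
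&\leq-d\delta E+N\varepsilon Y+\Lambda+\int v^{d}\big(f+h|DU|^{s}\big)\,dx .
\end{align*}
Let $(\alpha,P,g)$ be either $(0,p,f)$ or $(s,p/s,h)$, and put $\sigma=\sigma(\alpha,P)$. By H\"older's inequality, \eqref{sigma}, \eqref{J}, and \eqref{Y},
\begin{align*}
\int v^{d}g|DU|^{\alpha}\,dx&\leq\|g\|_{L_{P}}
\Big(\int v^{d+1}|DU|^{2}\,dx\Big)^{\alpha/2}
\Big(\int v^{d+\sigma}\,dx\Big)^{1-\alpha/2-1/P}\\
&\leq N\|g\|_{L_{P}}Y^{d/P}.
\end{align*}
Since $E=Y-\mu^{\theta}$, for small $\varepsilon$ we arrive at
\begin{align*}
\Phi'&\leq-\delta Y+N\mu^{\theta}+\Lambda
+N\|f\|_{L_{p}}Y^{d/p}+N\|h\|_{L_{p/s}}Y^{sd/p}\\
&\leq N\big(\mu^{\theta}+\Lambda+\|f\|_{L_{p}}^{q}+\|h\|_{L_{p/s}}^{\bar q}\big),
\end{align*}
the last step being Young's inequality. We finish by integrating over $(t,R^{2})$ and using \eqref{Phi}. \qed

To handle large $b$ we need to know that the first-order term is small for a suitable multiple of a given function.

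\begin{lemma}\label{lem split}
There is $\nu=\nu(d,p)>0$ such that, for any Borel $G\geq0$ on $\bar C_{R}$ and any integer $n\geq1$, one can find $j\in\{0,\dots,n-1\}$ and nonnegative $\Lambda(t)$, $h(t,x)$ satisfying
\begin{gather*}
|b|\,2^{-j}G\leq\Lambda+h\,(2^{-j}G)^{s},\\
\int_{0}^{R^{2}}\big(\Lambda(t)+\|h(t)\|_{L_{p/s}}^{\bar q}\big)\,dt
\leq Nn^{-\nu}\|b\|^{q}_{L_{p,q}(C_{R})}.
\end{gather*}
\end{lemma}

Proof. Take $\eta>0$ and put
$$
B(t)=\|b(t)\|_{L_{p}(B_{R})},\quad \Lambda=\eta B^{q},\quad
g_{j}=|b|\,2^{-j}G,\quad h_{j}=|b|^{s}g_{j}^{1-s}I_{g_{j}>\Lambda}.
$$
The first inequality holds with $h=h_{j}$ for every $j$. If $B(t)=0$, then $h_{j}(t,\cdot)=0$, so consider $t$ with $B(t)>0$. At each point the nonzero numbers $h_{j}$ form a geometric progression with ratio $2^{s-1}$, and they do not exceed $|b|^{s}\Lambda^{1-s}$. Hence
$$
\sum_{j}h_{j}^{p/s}\leq N\big(|b|^{s}\Lambda^{1-s}\big)^{p/s}.
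$$
Thus the numbers $y_{j}=\|h_{j}(t)\|_{L_{p/s}}/(B^{s}\Lambda^{1-s})$ lie in $[0,1]$ and satisfy $\sum_{j}y_{j}^{p/s}\leq N$. By H\"older's inequality
$$
\frac1n\sum_{j}y_{j}^{\bar q}\leq\frac1n\sum_{j}y_{j}\leq Nn^{-s/p}.
$$
Next, \eqref{line} implies $(s+q-sq)\bar q=q$, so that $(B^{s}\Lambda^{1-s})^{\bar q}=\eta^{(1-s)\bar q}B^{q}$. Therefore the average over $j$ of the integrals in question is at most
$$
\big(\eta+N\eta^{(1-s)\bar q}n^{-s/p}\big)\|b\|^{q}_{L_{p,q}(C_{R})}.
$$
We choose $\eta=n^{-\nu}$, where $\nu(1+(s-1)\bar q)=s/p$. \qed

Now we can show that a subsolution that is positive only on a thin set must grow very fast.

\begin{lemma}\label{lem thin}
There is $c=c(d,\delta,p)\in(0,1)$ with the following property. Let $u$ be smooth with $Lu\geq0$ in $\bar C_{R}$, and put
$$
\Theta=\int_{0}^{R^{2}}|\{x\in B_{R}:u(t,x)>0\}|^{\theta}\,dt .
$$
If a number $\kappa>0$ and an integer $n\geq1$ satisfy
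\begin{equation}\label{thin}
\kappa^{-1}+(2^{n}\kappa)^{1+d\theta}\Theta
+n^{-\nu}\|b\|^{q}_{L_{p,q}(C_{R})}\leq cR ,
\end{equation}
then $u(0,0)\leq e^{-c\kappa R}\max_{\bar C_{R}}u_{+}$.
\end{lemma}

Proof. We may assume that $u(0,0)>0$ and $\max u=1$. Apply Lemma \ref{lem split} to $G=I_{u>0}|Du|/(\kappa u)$, and put
$$
\lambda=2^{j}\kappa,\quad U=-\frac{1}{\lambda}\ln u_{+}\in[0,\infty],\quad
\psi=\frac{\varepsilon}{2R}\big(|x|^{2}+t-R^{2}\big).
$$
On $\{u>0\}$ we have $|DU|=2^{-j}G$ and
$$
L_{0}U=-\frac{Lu}{\lambda u}+\lambda a^{il}D_{i}UD_{l}U-b^{i}D_{i}U
\leq\frac{\lambda}{\delta}|DU|^{2}+\Lambda+h|DU|^{s}.
$$
Theorem \ref{thm main} applies with $k=\lambda/(\varepsilon\delta)$, because $k\geq\kappa\geq1/R$ and $\psi\geq0$ on $\partial'C_{R}$. Also $\{U+\psi<0\}\subset\{u>0\}$. Together with \eqref{thin} this gives
$$
\varepsilon R/2-U(0,0)\leq NcR .
$$
If $(N+1)c\leq\varepsilon/2$, then $U(0,0)\geq cR$, and $u(0,0)\leq e^{-c\lambda R}\leq e^{-c\kappa R}$. \qed

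Below we use the following classical facts about equations with {\em bounded\/} $b$ (Chapter III of \cite{LSU}). The first boundary value problem is uniquely solvable and obeys the maximum principle. Its solutions converge in $L_{2}$ if the coefficients converge boundedly almost everywhere, with \eqref{ell} preserved, and the free terms converge in $L_{2}$. Solutions of $Lu=0$ are continuous.

\medskip
{\bf Proof of Theorem \ref{thm max} (i)}. First let $a$ and $b$ be smooth, and let $f\ne0$ be smooth with compact support in the interior of $C_{R}$. Take $\lambda>0$ and $U=\pm u/\lambda$. Use Lemma \ref{lem split} with $n=1$, $G=|DU|$, and then Theorem \ref{thm main} with $\psi=0$, $k=1/R$. With all norms taken in $L_{p,q}(C_{R})$, we get
$$
|u|\leq N\lambda\big(R+\|b\|^{q}+\lambda^{-q}\|f\|^{q}\big).
$$
The choice $\lambda=\|f\|(R+\|b\|^{q})^{-1/q}$ yields \eqref{abp}. By approximation, \eqref{abp} extends to all $a$, all bounded $b$, and all $f\in L_{p,q}\subset L_{2}$.

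For general $b$ let $L^{(m)}$ be the operator with drift $b_{m}=bI_{|b|\leq m}$. An admissible solution satisfies
\begin{equation}\label{trunc}
L^{(m)}u=f_{m}:=f-I_{|b|>m}b^{i}D_{i}u,\quad f_{m}\to f\quad\text{in }L_{p,q},
\end{equation}
and \eqref{abp} follows as $m\to\infty$.

For existence, let $u_{m}$ solve $L^{(m)}u_{m}=f$ with zero boundary data. These functions satisfy \eqref{abp}, and the energy inequality gives
$$
\delta\|Du_{m}\|^{2}_{L_{2}}\leq
\big(\|b\|_{L_{2}}\|Du_{m}\|_{L_{2}}+\|f\|_{L_{1}}\big)\sup|u_{m}| .
$$
Hence a subsequence of $(u_{m},Du_{m})$ converges weakly in $L_{2}$. Since $b_{m}\to b$ strongly in $L_{2}$, the limit is the required solution. \qed

\section{Case when $d/p+1/q\leq1$ and $q\geq2$}

We keep \eqref{line} and assume that $\|b\|_{L_{p,q}}\leq K$ on the cylinders under consideration. The constants $N$ may now also depend on $K$.

\begin{lemma}\label{lem sup}
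Let $u$ be smooth with $Lu\geq0$ in $Q=[S,T]\times\bar B_{3/2}$. Assume that for all $A\geq1$
\begin{equation}\label{distr}
\int_{S}^{T}|\{x\in B_{3/2}:u(t,x)>e^{A}\}|^{\theta}\,dt\leq K_{1}A^{-d-1}.
\end{equation}
Then $u\leq N(d,\delta,p,K,K_{1})$ in $[S,T-1/4]\times\bar B_{1}$.
\end{lemma}

Proof. Since $\theta<1$, there is $\gamma>0$ such that $(1+3\gamma)(1+d\theta)<d+1$. For $A>1$ put
$$
R(A)=(\ln A)^{-\nu/2},\quad\kappa=A^{1+2\gamma},\quad
n=\lfloor\gamma\log_{2}A\rfloor .
$$
Suppose that $u(z)=e^{2A}$ and $\bar C_{R(A)}(z)\subset Q$, and consider $u-e^{A}$ in this cylinder. The first two terms in \eqref{thin} are bounded by a constant times a negative power of $A$. The third one is at most $N(\ln A)^{-\nu}$ for large $A$. Hence \eqref{thin} holds for $A\geq\bar A(d,\delta,p,K,K_{1})$. As $u(z)-e^{A}\geq1$, Lemma \ref{lem thin} provides a point $z'\in\bar C_{R(A)}(z)$ such that
$$
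u(z')=e^{2A'},\quad A'\geq c\kappa R(A)/2\geq A^{1+\gamma},
$$
where we have increased $\bar A$ if necessary. Increase it once more so that
$$
R(\bar A)\sum_{i\geq0}(1+\gamma)^{-i\nu/2}\leq1/4 .
$$

If $u(z_{0})\geq e^{2\bar A}$ at some $z_{0}\in[S,T-1/4]\times\bar B_{1}$, we repeat the step $z\mapsto z'$ starting from $z_{0}$. The sum of the radii is at most $1/4$, so all the cylinders stay in $Q$. The values of $u$ along the resulting sequence tend to infinity, which is impossible. \qed

It remains to verify \eqref{distr} for positive solutions and for their reciprocals. Let $\zeta=(2-|x|)_{+}$, and denote by $\bar W(t)$ the mean value of $W(t,\cdot)$ with respect to $\zeta^{2}\,dx$. We will use the weighted Poincar\'e inequality from \cite{Mo_64},
$$
\int(W-\bar W)^{2}\zeta^{2}\,dx\leq N\int|DW|^{2}\zeta^{2}\,dx .
$$
We also need an embedding theorem (Section II.3 of \cite{LSU}). If $T\leq4$ and $g$ vanishes on the lateral boundary of $(0,T)\times B_{2}$, then
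\begin{equation}\label{emb}
\|g\|^{2}_{L_{p_{1},q_{1}}}\leq N[g]^{2},\quad
[g]^{2}:=\sup_{t}\int g^{2}\,dx+\iint|Dg|^{2}\,dxdt ,
\end{equation}
provided that $1/2-1/d<1/p_{1}\leq1/2$ and $d/p_{1}+2/q_{1}\geq d/2$.

\begin{lemma}\label{lem log}
Let $T\in[1,4]$. Let a function $W$ and a vector field $F$ be smooth on $[0,T]\times\bar B_{2}$, and assume that $\bar W(0)=0$ and
\begin{equation}\label{logineq}
\partial_{t}W+\Div F+\frac{\delta}{2}|DW|^{2}\leq\frac{1}{2\delta}|b|^{2},\quad
|F|\leq\delta^{-1}|DW| .
\end{equation}
Then for all $A>0$
$$
\int_{1/4}^{T}|\{x\in B_{3/2}:W(t,x)>A\}|^{\theta}\,dt\leq NA^{-d-1}.
$$
\end{lemma}

Proof. {\em Step 1}. Multiplying \eqref{logineq} by $\zeta^{2}$ and integrating we get
$$
\bar W'+N^{-1}\int(W-\bar W)^{2}\zeta^{2}\,dx\leq\phi(t):=N\big(1+\|b(t)\|^{2}_{L_{p}}\big).
$$
Since $q\geq2$, we have $\int_{0}^{T}\phi\,dt\leq N_{1}$. The function $y(t)=\int_{0}^{t}\phi\,dr-\bar W(t)$ is nondecreasing, and $y(0)=0$. Where $W>N_{1}+A$ we have $W-\bar W\geq A+y$. Therefore
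\begin{equation}\label{weak}
\big|\{W>N_{1}+A\}\cap((0,T)\times B_{7/4})\big|
\leq N\int_{0}^{T}\frac{y'\,dt}{(A+y)^{2}}\leq\frac{N}{A}.
\end{equation}

{\em Step 2}. Let $\eta=\delta^{2}/(8d)$, $\chi(r)=1+\ln(1+e^{\eta r})$, and $Z=\chi(W)\geq1$. By \eqref{weak}
\begin{equation}\label{half}
\int_{0}^{T}\!\!\int_{B_{7/4}}Z^{1/2}\,dxdt\leq N .
\end{equation}
We have $0<\chi'\leq\eta$ and $0<\chi''\leq\eta\chi'$. Hence $\tilde F=\chi'(W)F$ satisfies $|\tilde F|\leq\delta^{-1}|DZ|$ and
$$
\partial_{t}Z+\Div\tilde F\leq-\frac{\delta}{4}\chi'|DW|^{2}+N|b|^{2}
\leq-\frac{2d}{\delta}|DZ|^{2}+N|b|^{2}.
$$
Take a smooth $\xi(t,x)\in[0,1]$ that equals one on $[1/4,T]\times B_{3/2}$ and vanishes for $t=0$ and for $|x|\geq7/4$. Let $m=2d(d+2)$. Multiply the last inequality by $Z^{d-1}\xi^{m}$ and integrate. Since
$$
|\tilde F|\,|D(Z^{d-1})|\leq(d/\delta)Z^{d-1}|DZ|^{2},
$$
we obtain, with $g=Z^{d/2}\xi^{m/2}$,
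\begin{equation}\label{cacc}
[g]^{2}+\iint Z^{d-1}|DZ|^{2}\xi^{m}\,dxdt\leq N(I_{1}+I_{2}),
\end{equation}
where
$$
I_{1}=\iint Z^{d}\xi^{m-2}\,dxdt,\quad I_{2}=\iint|b|^{2}Z^{d-1}\xi^{m}\,dxdt .
$$

The integrand of $I_{1}$ is $g^{2-4/m}Z^{1/(d+2)}$. Use H\"older's inequality with exponents $(d+2)/d$ and $(d+2)/2$, then \eqref{half}, and \eqref{emb} with $p_{1}=q_{1}=2(d+2)/d$. This gives $I_{1}\leq N[g]^{2-4/m}$.

The integrand of $I_{2}$ is at most $|b|^{2}g^{2-2/d}$. Hence $I_{2}\leq K^{2}\|g\|^{2-2/d}_{L_{p_{1},q_{1}}}$, where
$$
\frac{1}{p_{1}}=\frac{d}{d-1}\Big(\frac12-\frac1p\Big),\quad
\frac{1}{q_{1}}=\frac{d}{d-1}\Big(\frac12-\frac1q\Big).
$$
By \eqref{line} we have $1/2-1/d<1/p_{1}\leq1/2$ and
$$
\frac{d}{p_{1}}+\frac{2}{q_{1}}=\frac{d}{d-1}\Big(\frac d2-\frac1q\Big)\geq\frac d2 .
$$
So $I_{2}\leq N[g]^{2-2/d}$. Both powers of $[g]$ are less than two, and thus the left-hand side of \eqref{cacc} is at most $N$.

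{\em Step 3}. Let $G=Z^{(d+1)/2}\leq Z^{d}$. Since $\theta>1-2/d$, Sobolev's inequality in $B_{3/2}$ and Step 2 give
$$
\int_{1/4}^{T}\|G(t)\|^{2}_{L_{2/\theta}}\,dt
\leq N\int_{1/4}^{T}\big(\|DG(t)\|^{2}_{L_{2}}+\|G(t)\|^{2}_{L_{1}}\big)\,dt\leq N .
$$
On $\{W>A\}$ we have $G^{2}\geq(\eta A)^{d+1}$, and Chebyshev's inequality finishes the proof. \qed

\medskip
{\bf Proof of Theorems \ref{thm harnack} (i) and \ref{thm max} (ii)}. By decreasing $p$ and $q$ we may assume \eqref{line}.

First suppose that $f=0$ and that $a,b,u$ are smooth in $\bar C_{2}$. If $\|u\|_{L_{1}(C_{2})}\leq1$, then for $\pm u$ the left-hand side of \eqref{distr} with $[S,T]=[0,4]$ is at most $Ne^{-\theta A}$. So Lemma \ref{lem sup} gives $|u|\leq N$ in $C_{1}$.

To prove \eqref{harnack} we may assume that $u>0$. After multiplying $u$ by a constant we may also assume that $W=\ln u$ satisfies $\bar W(3/2)=0$. We have
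$$
\partial_{t}W+\Div(aDW)+a^{ij}D_{i}WD_{j}W+b^{i}D_{i}W=0 .
$$
Hence both $W(3/2+t,x)$ and $-W(3/2-t,x)$ satisfy \eqref{logineq}, with $F=aDW$ and $b$ evaluated at $(3/2\pm t,x)$. By Lemma \ref{lem log}, condition \eqref{distr} holds for $u$ with $[S,T]=[7/4,4]$ and for $1/u$ with $[S,T]=[0,5/4]$. Since $L(1/u)\geq0$, Lemma \ref{lem sup} shows that $u\leq N$ in $C_{1}(2,0)$ and $1/u\leq N$ in $C_{1}$. This is \eqref{harnack}.

Next let $a$ be measurable, $b$ bounded, and $f=0$. For $r<2$ solve the equations with mollified coefficients in $C_{r}$ with boundary data $u$. Their solutions converge to $u$ in $L_{2}$, are smooth in $\bar C_{r'}$ for $r'<r$, and are nonnegative if $u$ is. We apply the above result, rescaled to $C_{r'}$, and pass to the limit. Then we let $r'\uparrow2$, using the continuity of $u$.

In the general case use \eqref{trunc}. Write $u=u_{m}'+u_{m}''$, where $L^{(m)}u_{m}''=f_{m}$, $u_{m}''=0$ on $\partial'C_{2}$, and $L^{(m)}u_{m}'=0$. Estimate \eqref{abp} for $u_{m}''$ and the local estimate for $u_{m}'$ prove Theorem \ref{thm max} (ii). If $f=0$ and $u\geq0$, then $u_{m}''\to0$ uniformly. We get \eqref{harnack} by applying it to $u_{m}'+\sup|u_{m}''|\geq0$ and letting $m\to\infty$. \qed

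\section{Case when $d/p+1/q>1$ or $q<2$}

Theorem \ref{thm harnack} (ii) follows from the two lemmas of this section. We denote the standard basis vectors by $e_{i}$. The first example is a small, rapidly moving trap; compare with the moving balls in \cite{AD_23}.

\begin{lemma}
Let $d/p+1/q>1$ and $a=(\delta^{ij})$. For any $K,M>0$ there are a bounded $b$ with $\|b\|_{L_{p,q}(C_{2})}\leq K$ and a solution $u\geq0$ of $Lu=0$ in $C_{2}$ for which \eqref{harnack} fails with $N=M$.
\end{lemma}

Proof. Fix $\gamma\in(0,1)$ with $(1-\gamma)d/p+1/q>1$. For large $n$ put $r=n^{\gamma-1}$, $\xi=x-4nte_{1}$,
$$
\Gamma=\{(t,x):0\leq t<1/n,\ |\xi|<r\},\quad b=n(4e_{1}-\xi/r)I_{\Gamma}.
$$
Then $\|b\|_{L_{p,q}}\leq Nn^{1-1/q}r^{d/p}\to0$ as $n\to\infty$. Let $u$ solve $Lu=0$ in $(0,4)\times B_{3}$ with zero lateral data and with $u(4,\cdot)$ equal to a fixed nonzero function from $C_{0}^{\infty}(B_{3})$ with values in $[0,1]$. Then $\sup_{C_{1}(2,0)}u$ is positive and independent of $n$.

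Let $\lambda=n/(4r)$ and $\Psi=\exp(\lambda(|\xi|^{2}-r^{2}))$. In $\Gamma$ we have
$$
L\Psi=(2d\lambda-4\lambda^{2}|\xi|^{2})\Psi\leq\rho:=2d\lambda e^{d/2-\lambda r^{2}}.
$$
The tube $\Gamma$ leaves $B_{3}$ before time $1/n$. So on the parabolic boundary of $\Gamma\cap\{|x|<3\}$ either $\Psi=1$ or $u=0$. By the maximum principle $u\leq\Psi+\rho(1-t)$ in this set. Since $\lambda r^{2}=n^{\gamma}/4$, we conclude that $u(0,0)\to0$. \qed

The second example has a different mechanism. The leading coefficients make the gradient of the solution very large on a small set of times, and the drift acts only at those times. Passing from one Fourier mode to another in a transversal direction is a device known from counterexamples to unique continuation; see \cite{KLP_25} and the references there.

\begin{lemma}\label{lem cascade}
Let $q\in[1,2)$. There is $\delta=\delta(q)>0$ such that, for any $K,M>0$, there are $a$ satisfying \eqref{ell}, a bounded $b$ with $\|b\|_{L_{\infty,q}(C_{2})}\leq K$, and a solution $v$ of $Lv=0$ with
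$$
|v-(3+x^{1}+Mt)|<1\quad\text{in }C_{2}.
$$
In particular, $v>0$, $\inf_{C_{1}}v\leq4$, and $\sup_{C_{1}(2,0)}v\geq2M$.
\end{lemma}

Proof. It suffices to treat $d=2$. We write $(x,y)$ for the space variables and $I$ for the unit matrix, and we let $(\xi\otimes\eta)\omega=(\eta\cdot\omega)\xi$. Until the last step we deal with the forward equation
$$
\partial_{t}u=\Div(aDu)+b\cdot Du
$$
with coefficients that are $2\pi$-periodic in $x$ and $y$. Averages over the period are denoted by $\langle\cdot\rangle$. Unless $b$ is specified, it is zero.

{\em Step 1: from one mode to another}. The fields
$$
\Xi=(\cos x\cos y,\ 2\sin x\sin y),\quad \Xi^{*}=(2\sin x\sin y,\ \cos x\cos y)
$$
have length at most $2$ and satisfy $\Div(\Xi\sin x)=\cos y$, $\Div(\Xi^{*}\sin y)=\cos x$. Hence the equation is satisfied by
\begin{align*}
a_{*}&=I-\tfrac14\Xi\otimes e_{1},& u&=e^{-t}\big(\cos x+\tfrac t4\cos y\big),& 0&\leq t\leq4,\\
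a_{*}&=I+\tfrac14\Xi^{*}\otimes e_{2},& u&=e^{-t}\big((2-\tfrac t4)\cos x+\cos y\big),& 4&< t\leq8 .
\end{align*}
Thus $\cos x$ turns into $e^{-8}\cos y$, and $\|a_{*}-I\|\leq1/2$.

Fix an integer $\ell\geq2$ such that
$$
\gamma:=8/\ln\ell<2/q-1 ,
$$
and put $\delta=1/(2\ell^{2})$ and $S=\operatorname{diag}(1,1/\ell)$. For an integer $n\geq1$, the function $u(n^{2}t,nx,n\ell y)$ solves the equation with the matrix $Sa_{*}(n^{2}t,nx,n\ell y)S$, which satisfies \eqref{ell}. So $\cos nx$ can be turned into $e^{-8}\cos n\ell y$ in time $8n^{-2}$. The same is true with $x$ and $y$ interchanged. Let $k=\ell^{2m}$. Making $2m$ such steps, we get coefficients that turn $\cos y$ into $k^{-\gamma}\cos ky$ in time less than $11$.

{\em Step 2: one cycle}. We start from $u=x$ and go through four stages. At all times $u=x+\chi$ with periodic $\chi$. The mean $\langle\chi\rangle$ changes only while $b\ne0$.

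(a) For $0\leq t\leq1$ take
$$
a=I\pm\tfrac{1+t}{4}\sin y\;e_{2}\otimes e_{1},\quad u=x\pm\tfrac t4\cos y .
$$

(b) Continue with the coefficients from the end of Step 1, which do not depend on the sign in (a). By linearity the two possible final states differ by $\frac12k^{-\gamma}\cos ky$. We fix the sign in (a) so that at the end of this stage
$$
|\langle\chi\cos ky\rangle|\geq k^{-\gamma}/8 .
$$

(c) For a time interval of length $k^{-2}$ take $a=I$ and $b=\pm\epsilon\sin(ky)\,e_{2}$, where $\epsilon\in(0,1)$. Then
$$
\frac{d}{dt}\langle\chi\rangle=\mp\epsilon k\langle\chi\cos ky\rangle .
$$
The solution depends continuously on $\epsilon$, and for $\epsilon=0$ the quantity $\langle\chi\cos ky\rangle$ decays exactly like $e^{-k^{2}t}$. Hence, for the proper sign and all small $\epsilon$, at the end of this stage
\begin{equation}\label{gain}
\langle\chi\rangle=-h,\quad h\geq\epsilon k^{-1-\gamma}/16,
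\end{equation}
and $h\to0$ as $\epsilon\to0$.

(d) Up to now the energy inequality gives $(d/dt)\langle\chi^{2}\rangle\leq N(\delta)(1+\langle\chi^{2}\rangle)$, and less than $13$ units of time have passed. So $\langle\chi^{2}\rangle\leq N(\delta)$. Take $a=I$ for a time depending only on $\delta$, so long that at its end $\chi=-h+\Div Z$, where $Z$ is a smooth periodic field with $|Z|,|D\Div Z|\leq1/10$. Finally, counting time from this moment, put
$$
u=x-h+(1-t)\Div Z,\quad a=I+\frac{(e_{1}-Z-Du)\otimes Du}{|Du|^{2}},
\quad 0\leq t\leq1 .
$$
Then $\|a-I\|\leq2/9$ and $\Div(aDu)=-\Div Z=\partial_{t}u$.

The cycle takes $x$ into $x-h$. Its duration $T$ is independent of $\epsilon$ and satisfies $1\leq T\leq N(\delta)$. By the maximum principle in stage (c), for fixed $k$ the function $\chi$ is bounded during the cycle uniformly in $\epsilon$.

{\em Step 3: rescaling}. Extend $a$ and $b$ periodically in $t$, and extend $u$ by $u(t+T,\cdot)=u(t,\cdot)-h$. Put $r=h/(MT)$ and
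$$
v(t,x,y)=3+r\,u(-t/r^{2},x/r,y/r).
$$
For fixed $k$ we have $r\to0$ and $v=3+x+Mt+O(r)$ as $\epsilon\to0$. The function $v$ solves an equation $Lv=0$ whose matrix satisfies \eqref{ell}. By \eqref{gain} its drift is bounded by $\epsilon/r\leq16MTk^{1+\gamma}$. For $r\leq1$ the drift vanishes for all $t\in(0,4)$ outside a set of measure $8k^{-2}$. So its $L_{\infty,q}(C_{2})$-norm is at most
$$
N(\delta)Mk^{1+\gamma-2/q}.
$$
We first choose $k$ large and then $\epsilon$ small. \qed

\begin{remark}
The matrix in Lemma \ref{lem cascade} can be made symmetric at the cost of decreasing $\delta$. Where $\xi=Dv\ne0$, put $F=a\xi$ and replace $a$ with
$$
I-\frac{\xi\otimes\xi}{|\xi|^{2}}+\frac{F\otimes F}{F\cdot\xi}.
$$
This matrix is positive definite and maps $\xi$ to $F$. By homogeneity and compactness its eigenvalues lie between two positive constants depending only on $d$ and $\delta$. Where $Dv=0$, take the unit matrix.
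\end{remark}

\section{Application to drifts in Morrey classes}\label{sec morrey}

For $p\in[1,d+2]$ consider the scale invariant condition
\begin{equation}\label{morrey}
\int_{C_{R}(z)}|b|^{p}\,dxdt\leq K^{p}R^{d+2-p},\quad R>0,\quad z\in\bR^{d+1}.
\end{equation}
For $p=d+1$ this is the class of drifts from \cite{Kr_21}, with no smallness imposed.

\begin{theorem}\label{thm morrey}
(i) Let $p\geq d+1$ and let \eqref{morrey} hold. There are $\alpha\in(0,1)$ and $N$, depending only on $d,\delta,K$, such that every solution of $Lu=0$ in $C_{2}$ that is admissible for the pair $(d+1,d+1)$ satisfies
$$
\osc_{C_{R}(z)}u\leq NR^{\alpha}\osc_{C_{2}}u,\quad z\in C_{1},\quad R\leq1 .
$$

(ii) Let $p<d+1$ and $a=(\delta^{ij})$. There are bounded drifts satisfying \eqref{morrey} with a common $K=K(d,p)$, and corresponding uniformly bounded solutions $u_{n}$ of $Lu=0$ in $C_{2}$, such that the functions $u_{n}(0,\cdot)$ are not equicontinuous at the origin.
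\end{theorem}

For $p<d$ assertion (ii) is easy, since \eqref{morrey} then allows drifts of the size of any multiple of $1/|x|$. To reach all $p<d+1$ we use It\^o's equation
\begin{equation}\label{ito}
x_{t}=x+\sqrt2\,w_{t}+\int_{0}^{t}b(r,x_{r})\,dr ,
\end{equation}
where $w_{t}$ is a Wiener process in $\bR^{d}$. For bounded Borel $b$ it has a weakly unique solution, which is a Markov process. We will construct drifts that carry the process arbitrarily far in bounded time. The probability of failure is kept small by repeating each operation, in the spirit of \cite{vN_56}.

\begin{lemma}\label{lem sweep}
Let $p\in[1,d+1)$. There are $K<\infty$, $\tau\in(0,1]$, and bounded Borel drifts $b_{n}$, $n\geq0$, with the following properties. They satisfy \eqref{morrey}, they vanish unless $t\in[0,\tau]$ and $|x^{2}|\leq3$, and the solution of \eqref{ito} with $b=b_{n}$ and $x=0$ satisfies $P(x^{1}_{\tau}\geq2^{n})\geq1/2$.
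\end{lemma}

Proof. {\em Step 1: construction}. Fix an integer $\ell\geq8$ with $2\ell^{p-d-1}<1$, and put $m=2\ell$, $\eta=1/(2m^{2})$. Choose $\tau\in(0,1]$ such that, with probability at least $1-\eta/4$, every coordinate of $\sqrt2\,w$ has oscillation at most $1$ on $[0,\tau]$.

Divide $[0,\tau]$ into two halves, and divide each half into $m$ equal slots numbered $j=0,\dots,m-1$. Each slot begins with a {\em pushing\/} interval of length $\sigma\leq\tau/(8\ell)$, which is immediately followed by a {\em working\/} interval of length $\tau/\ell^{2}$. Choose $\sigma$ such that, with probability at least $1-\eta/4$, every coordinate of $\sqrt2\,w$ has oscillation at most $1/\ell$ on every pushing interval. Let $\Omega_{0}$ be the intersection of the two events just described, so that $P(\Omega_{0})\geq1-\eta/2$.

Put $b_{-1}=0$. For $n\geq0$ let
$$
\Pi_{n}=[-3,2^{n}+3]\times[-3,3]^{d-1},\quad y_{j}=1+j2^{n-1}/\ell ,
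$$
so that $y_{0}=1$ and $y_{m}=2^{n}+1$. On the pushing intervals define
$$
b_{n}(t,x)=\frac{4}{\sigma}\big(1,-\operatorname{sign}x^{2},\dots,-\operatorname{sign}x^{d}\big)I_{\Pi_{n}}(x).
$$
On the $j$th working interval of either half, with left endpoint $t'$, define
$$
b_{n}(t,x)=\ell\,b_{n-1}\big(\ell^{2}(t-t'),\ell(x-y_{j}e_{1})\big).
$$
At all other times let $b_{n}=0$. By induction,
\begin{equation}\label{signs}
b_{n}^{1}\geq0,\quad\text{and}\quad x^{i}b_{n}^{i}\leq0\quad\text{for each }i\geq2 .
\end{equation}

{\em Step 2: the probability}. We prove by induction on $n$ that
\begin{equation}\label{claim}
P(x_{\tau}^{1}<2^{n})\leq\eta\quad\text{if}\quad x^{1}\geq0,\quad
|x^{i}|\leq1,\quad i\geq2 .
\end{equation}
Consider the event $\Omega_{1}=\Omega_{0}\cap\{x^{1}_{\tau}<2^{n}\}$. On it, by \eqref{signs}, $x^{1}_{t}\geq x^{1}_{r}-1$ for $r\leq t\leq\tau$. Hence
\begin{equation}\label{range}
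-1\leq x^{1}_{t}<2^{n}+1,\quad t\leq\tau .
\end{equation}
For $i\geq2$, on any time interval where $x^{i}_{t}\ne0$, the growth of $|x^{i}_{t}|$ is at most the oscillation of $\sqrt2\,w^{i}$. Thus $|x^{i}_{t}|\leq2$, and the path stays in $\Pi_{n}$.

Consequently, on $\Omega_{1}$ each pushing interval increases $x^{1}_{t}$ by at least $3$. For $i\geq2$ the coordinate $x_{t}^{i}$ must vanish somewhere on this interval, because $2-4+1<0$. So $|x^{i}_{t}|\leq1/\ell$ at its end. For $n=0$ the first push already contradicts \eqref{range}. Hence $P(\Omega_{1})=0$, and \eqref{claim} holds.

Let $n\geq1$. Say that the $j$th working interval of a half {\em fails\/} if at its beginning $x^{1}_{t}\geq y_{j}$ and $|x^{i}_{t}|\leq1/\ell$ for $i\geq2$, whereas at its end $x^{1}_{t}<y_{j+1}$. By the Markov property, scaling, and the induction hypothesis, the conditional probability of a failure, given the past, is at most $\eta$.

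On $\Omega_{1}$ each half contains a failure. Indeed, at the beginning of its first working interval $x^{1}_{t}\geq-1+3\geq y_{0}$. From the end of a working interval to the beginning of the next one, $x^{1}_{t}$ changes by at least $-1+3>0$. So without a failure $x^{1}_{t}$ would reach $y_{m}=2^{n}+1$, contrary to \eqref{range}. Therefore
$$
P(\Omega_{1})\leq(m\eta)^{2}=\eta/2 ,
$$
and \eqref{claim} follows.

{\em Step 3: the Morrey norm}. Unfolding the definition, we see that for $0\leq k\leq n$ the drift $b_{n}$ contains copies of $b_{n-k}$ scaled down by $\ell^{k}$. We call them copies of generation $k$. They occupy nonoverlapping time intervals of length $\tau\ell^{-2k}$. Each has a box $ye_{1}+\ell^{-k}\Pi_{n-k}$ and a core $[y,y+\ell^{-k}2^{n-k}]\subset\bR$. Let $\Gamma_{k}$ be the union, over generation $k$, of the products of the time interval and the box. At any time at most one copy is pushing, so
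$$
|b_{n}|^{p}\leq N\sum_{k=0}^{n}\ell^{kp}I_{\Gamma_{k}} .
$$
Here and below $N=N(d,p)$.

Let $i\leq k$. The copies of generation $k$ inside one copy of generation $i$ split into $2^{k-i}$ families, according to the halves chosen at the $k-i$ steps. By induction, the cores in one family tile an interval. Since their length is at least $\ell^{-k}$, any hyperplane $x^{1}=\text{const}$ meets at most $8$ boxes of a family.

Given $C_{R}(z)$, define $i$ by $\ell^{-i-1}<R\leq\ell^{-i}$ if $R\leq1$, and put $i=0$ if $R>1$. The time interval of $C_{R}(z)$ meets those of at most $2+1/\tau$ copies of generation $i$. Integrating in $x^{1}$ last, we get
$$
|\Gamma_{k}\cap C_{R}(z)|\leq NR\,2^{k-i}\ell^{-k(d+1)},\quad k\geq i .
$$
Hence, by the choice of $\ell$,
$$
\int_{C_{R}(z)}|b_{n}|^{p}\,dxdt\leq NR^{d+2}\sum_{0\leq k<i}\ell^{kp}
+NR\sum_{k\geq i}2^{k-i}\ell^{k(p-d-1)}\leq NR^{d+2-p},
$$
which is \eqref{morrey}. \qed

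\medskip
{\bf Proof of Theorem \ref{thm morrey}}. (i) By H\"older's inequality we may assume that $p=d+1$. Condition \eqref{morrey} is preserved by translations and by the substitution $b\to Rb(R^{2}t,Rx)$. So Theorem \ref{thm harnack} (i) holds in every $C_{2R}(z)\subset C_{2}$ with the same constant $N>1$. We may assume that $u$ is bounded. Apply the theorem to $u-\inf u$ and to $\sup u-u$, where the extrema are over $C_{2R}(z)$, and add the results. This gives
$$
\osc_{C_{R}(z)}u\leq(1-1/N)\osc_{C_{2R}(z)}u ,
$$
and (i) follows by iteration.

(ii) The drifts $\hat b_{n}=2^{n}b_{n}(4^{n}t,2^{n}x)$ satisfy \eqref{morrey} and vanish for $t>t_{n}:=4^{-n}\tau$. Let $u_{n}$ be the bounded solution of
$$
\partial_{t}u+\Delta u+\hat b_{n}^{i}D_{i}u=0,\quad t<4,\qquad u(4,x)=\arctan x^{1},
$$
and let $g(t,x^{1})$ be the solution of the same problem without drift. The function $g$ is odd and strictly increasing in $x^{1}$. By It\^o's formula
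$$
u_{n}(0,x)=Eg(t_{n},x^{1}_{t_{n}}),
$$
where $x_{t}$ solves \eqref{ito} with $b=\hat b_{n}$.

If $x=0$, then $x^{1}_{t_{n}}\geq\sqrt2\,w^{1}_{t_{n}}$ by \eqref{signs}, and $P(x^{1}_{t_{n}}\geq1)\geq1/2$ by Lemma \ref{lem sweep}. Hence
$$
\liminf_{n\to\infty}u_{n}(0,0)\geq g(0,1)/2>0 .
$$
If $x=2^{-n/2}e_{2}$, then the probability of reaching $\{|x^{2}|\leq3\cdot2^{-n}\}$ by time $t_{n}$ tends to zero. Outside this set there is no drift, and so $u_{n}(0,2^{-n/2}e_{2})\to g(0,0)=0$. This proves (ii). \qed

\begin{thebibliography}{99}

\bibitem{AD_23} D. Albritton and H. Dong, {\em Regularity properties of passive scalars with rough divergence-free drifts\/}, arXiv:2107.12511.

\bibitem{AS_67} D.G. Aronson and J. Serrin, {\em Local behavior of solutions of quasilinear parabolic equations\/}, Arch. Rational Mech. Anal. 25 (1967), 81--122.

\bibitem{Ch_16} G. Chen, {\em Non-divergence parabolic equations of second order with critical drift in Morrey spaces\/}, arXiv:1602.00819.

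\bibitem{GT} D. Gilbarg and N.S. Trudinger, ``Elliptic partial differential equations of second order'', 2nd ed., Springer, 1983.

\bibitem{IKR_16} M. Ignatova, I. Kukavica, and L. Ryzhik, {\em The Harnack inequality for second-order parabolic equations with divergence-free drifts of low regularity\/}, Comm. Partial Differential Equations 41 (2016), 208--226.

\bibitem{Kr_21} N.V. Krylov, {\em On the heat equation with drift in $L_{d+1}$\/}, arXiv preprint, January 2021.

\bibitem{Kr_26} N.V. Krylov, ``Stochastic It\^o equations and parabolic second-order equations with singular drift'', arXiv:2605.03236.

\bibitem{KS_80} N.V. Krylov and M.V. Safonov, {\em A certain property of solutions of parabolic equations with measurable coefficients\/}, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980), 161--175.

\bibitem{KLP_25} S. Krymskii, A. Logunov, and F. Pagano, {\em Eigenfunctions with double exponential rate of localization\/}, arXiv:2501.15354.

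\bibitem{LSU} O.A. Ladyzhenskaya, V.A. Solonnikov, and N.N. Ural'tseva, ``Linear and quasi-linear equations of parabolic type'', Amer. Math. Soc., 1968.

\bibitem{Mo_64} J. Moser, {\em A Harnack inequality for parabolic differential equations\/}, Comm. Pure Appl. Math. 17 (1964), 101--134.

\bibitem{Mo_71} J. Moser, {\em On a pointwise estimate for parabolic differential equations\/}, Comm. Pure Appl. Math. 24 (1971), 727--740.

\bibitem{NU_85} A.I. Nazarov and N.N. Ural'tseva, {\em Convex-monotone hulls and estimates of the maximum of the solution of a parabolic equation\/}, Zap. Nauchn. Sem. LOMI 147 (1985), 95--109.

\bibitem{NU_12} A.I. Nazarov and N.N. Ural'tseva, {\em The Harnack inequality and related properties for solutions to elliptic and parabolic equations with divergence-free lower-order coefficients\/}, St. Petersburg Math. J. 23 (2012), 93--115.

\bibitem{vN_56} J. von Neumann, {\em Probabilistic logics and the synthesis of reliable organisms from unreliable components\/}, in ``Automata Studies'', Princeton Univ. Press, 1956, 43--98.

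\bibitem{SVZ_13} L. Silvestre, V. Vicol, and A. Zlato\v s, {\em On the loss of continuity for super-critical drift-diffusion equations\/}, Arch. Ration. Mech. Anal. 207 (2013), 845--877.

\end{thebibliography}

\end{document}
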